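\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{mathpazo}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fitt}{\operatorname{Fitt}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\wdim}{\operatorname{wdim}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\FF}{\mathbb{F}}

\begin{document}

\title[Coherent perfect closures and a question of Artin]
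{Coherent perfect closures and a question of Artin on surface
singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a two-dimensional complete normal local domain of prime
characteristic with algebraically closed residue field. We prove that
its perfect closure $R_\infty$ is coherent if and only if the
punctured spectrum of $R$ is simply connected. In every prime
characteristic we then give a hypersurface which satisfies these
conditions and has no regular module-finite extension. This answers
negatively Artin's question of 1977, whether a surface singularity
with finite local fundamental group is covered by a smooth one. It
also gives a Noetherian ring whose perfect closure is coherent but is
not the perfect closure of a regular ring.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a domain of prime characteristic $p$. Write $R^+$ for its
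absolute integral closure and $R_\infty:=\bigcup_eR^{1/p^e}$ for its
perfect closure. One calls $R$ \emph{$F$-coherent} if $R_\infty$ is
coherent. Asgharzadeh \cite{A1} showed that the perfect closure of an
$F$-coherent Noetherian local domain has global dimension at most
$\dim R+1$, and Shimomoto \cite{Sh} studied tight closure over such
rings. Bhatt and Scholze \cite{BS} later proved that the global
dimension is finite for the perfect closure of every finitely
generated algebra over a perfect field. So it is coherence, and not
finite global dimension, that makes $R_\infty$ resemble a regular
ring.

By Kunz's theorem, $R$ is $F$-coherent whenever it has a \emph{regular
model}, that is, a regular Noetherian ring $S$ with $S_\infty\cong
R_\infty$. The converse is a basic question about these rings; see
\cite{Sh} and \cite{A2}. The coherent perfect ring without a regular
model in \cite[Example 4.2]{A2} is not the perfect closure of any
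Noetherian ring.

In dimension two this question meets an older one. Mumford \cite{Mu}
proved that a normal complex surface germ with simply connected link
is smooth. In characteristic $p$ this fails, because purely
inseparable quotients of smooth germs are simply connected. Artin
\cite{Ar} asked whether a normal surface singularity with finite local
fundamental group is at least the image of a smooth germ under a
finite map, and he proved that this is so for rational double points.
Esnault and Viehweg \cite{EV} restate the question and study it
through the local Nori fundamental group scheme. To our knowledge both
questions have remained open. Our first result answers them.

\begin{theorem}\label{main}
Let $k$ be an algebraically closed field of characteristic $p$, let
$\tau\in k$ be transcendental over $\FF_p$, and let $q\geq4$ be a
power of $p$. Set
$$R:=k[[x,y,w]]/\bigl(w^q+x^qy^q(w+\tau)+x^{2q+1}+y^{2q+1}\bigr).$$
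\begin{enumerate}
\item[i)] $R$ is a normal domain, and its punctured spectrum has no
nontrivial connected finite \'etale cover.
\item[ii)] No module-finite extension of $R$ is a regular local ring.
\item[iii)] $R_\infty$ is coherent. However, neither $R_\infty$ nor
any integral extension domain of it is the perfect closure of a
regular Noetherian ring.
\end{enumerate}
\end{theorem}

Our second result shows what is true instead. Mumford's criterion
holds in characteristic $p$, once smoothness of $R$ is replaced by
coherence of $R_\infty$.

\begin{theorem}\label{mumford}
Let $(R,\fm)$ be a two-dimensional complete normal local domain of
prime characteristic with algebraically closed residue field, and set
$U:=\Spec R\setminus\{\fm\}$. The following are equivalent:
\begin{enumerate}
\item[i)] $R_\infty$ is coherent,
\item[ii)] $R_\infty$ has weak dimension at most two,
\item[iii)] $R^+$ is flat over $R_\infty$,
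\item[iv)] every vector bundle on $U$ is trivialized by some power of
Frobenius,
\item[v)] the \'etale fundamental group $\pi_1(U)$ is trivial.
\end{enumerate}
\end{theorem}

Two earlier ideas are essential here. The use of Hrushovski's theorem
to produce Frobenius-periodic bundles comes from the proof by Esnault
and Mehta \cite{EM} of Gieseker's conjecture for projective varieties.
Their argument uses projective moduli spaces and specialization of
$\pi_1$. On $U$ we replace these by a local boundedness theorem and by
a lifting of periodic points. Next, the ring of Theorem \ref{main}
lies on the geometric generic fiber of a function on $\mathbb{A}^3$,
and Schr\"oer \cite{Sc} observed that such singularities are simply
connected. The new ingredient in Theorem \ref{main} is an obstruction
to regular covers, given by local cohomology along the diagonal.

All rings are commutative. Section 2 fixes notation and lists the
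results that we quote. Section 3 proves the boundedness theorem, and
Section 4 deduces Theorem \ref{mumford}. Section 5 sets up the
obstruction, and Section 6 computes it and proves Theorem \ref{main}.
Parts i) and ii) of Theorem \ref{main} do not depend on Sections 3
and 4. Section 7 records what remains open.

\section{Preliminaries}

By a \emph{surface singularity} we mean a ring $(R,\fm,k)$ as in
Theorem \ref{mumford}, and $U$ always denotes its punctured spectrum.
We identify $k$ with the unique coefficient field of $R$. The letter
$F$ denotes absolute Frobenius.

\textbf{2.A. Vector bundles and the perfect closure.} Let $B\supseteq
R$ be a normal domain which is integral over $R$. Let $U_B$ be the
inverse image of $U$ in $\Spec B$. For a vector bundle $E$ on $U$, let
$E_B$ be its pullback to $U_B$, and set $M_B(E):=\Gamma(U_B,E_B)$. We
call $E$ \emph{Frobenius-trivial} if $F^{e*}E$ is trivial for some
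$e$.

\begin{lemma}\label{bundle} Keep the above notation.
\begin{enumerate}
\item[i)] The vector bundles on $U$ are exactly the kernels of maps
$\varphi:\cO_U^a\to\cO_U^b$. If $E=\ker\varphi$, then
$M_B(E)=\ker(\varphi:B^a\to B^b)$.
\item[ii)] $E$ is Frobenius-trivial if and only if $E_{R_\infty}$ is
trivial, and if and only if $M_{R_\infty}(E)$ is a finitely generated
projective $R_\infty$-module.
\end{enumerate}
\end{lemma}

\begin{proof}
i) Such kernels are bundles, since $U$ is regular of dimension one.
Conversely, $U$ is quasi-affine, so we may dualize a free presentation
of $E^\vee$. The map $U_B\to U$ is torsion-free, hence flat. Also
$\Gamma(U_B,\cO)=B$, since $B$ is a directed union of two-dimensional
Noetherian normal domains. This gives the formula.

ii) The scheme $U_{R_\infty}$ is the inverse limit of the iterates of
$F:U\to U$, which gives the first equivalence. It is quasi-affine, so
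$E_{R_\infty}$ is the sheaf associated with $M_{R_\infty}(E)$. As
$R_\infty$ is local, the second equivalence follows.
\end{proof}

\textbf{2.B. Quoted results.} Besides Zariski--Nagata purity and
Kunz's theorem on flatness of Frobenius, we need the following.

\begin{lemma}\label{quote}\
\begin{enumerate}
\item[i)] (\cite[Proposition 4.1.1]{Ka}, \cite{LS}) A vector bundle
$E$ on $U$ with $F^{l*}E\cong E$ for some $l\geq1$ is trivialized by a
finite \'etale cover of $U$.
\item[ii)] (Hrushovski \cite{Hr}; see \cite[Theorem 0.1]{Va}) Let $Y$
be a geometrically irreducible variety over $\FF_Q$, with $Q$-power
Frobenius $\Fr$. Let $C\subseteq Y\times Y$ be a geometrically
irreducible locally closed subvariety with both projections dominant.
Then $C$ meets the graph of $\Fr^n$ for all large $n$.
\item[iii)] (\cite[III.5.5]{PS}; see also \cite[Theorem 2.9]{HL}) Let
$T=k[[u_1,\ldots,u_n]]$ with $k$ algebraically closed of
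characteristic $p$. Let $J$ be an ideal such that $\dim T/J\geq2$ and
the punctured spectrum of $T/J$ is connected. Then $H^i_J(T)=0$ for
$i\geq n-1$.
\item[iv)] (\cite[Th\'eor\`eme 5]{El}) The punctured spectra of a
Noetherian Henselian local ring and of its completion have the same
finite \'etale covers.
\item[v)] (\cite[Lemmas 2.3 and 2.4, Corollary 2.5]{A1}) If $R$ is a
complete local domain of characteristic $p$ and $R_\infty$ is
coherent, then $\wdim R_\infty\leq\dim R$.
\end{enumerate}
\end{lemma}

\section{A boundedness theorem}

Let $R$ be a surface singularity. Fix a system of parameters $x,y$,
and set $P:=k[[x,y]]$ and $\fq:=(x,y)$. Then $R$ is finite and free
over $P$. For a field $K\supseteq k$, put
$$R_K:=R\otimes_PK[[x,y]],$$ and let $U_K$ be its punctured spectrum.
Since $k$ is perfect, $P\to K[[x,y]]$ is a regular homomorphism
\cite{An}. Hence $R_K$ is a complete normal local domain, with maximal
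ideal $\fm R_K$ and residue field $K$.

Let $f=(f_0,\ldots,f_r)\in R_K^{r+1}$ generate an ideal $(f)$ of
finite colength. Then
$$E_f:=\operatorname{coker}(f:\cO_{U_K}\longrightarrow\cO_{U_K}^{r+1})$$
is a vector bundle of rank $r$ with trivial determinant. We have
$F^*E_f\cong E_{f^p}$, where $f^p:=(f_0^p,\ldots,f_r^p)$.

\begin{theorem}\label{bounded}
For every $r\geq1$ there is an integer $c$ with the following
property. For every field $K\supseteq k$, every vector bundle of rank
$r$ with trivial determinant on $U_K$ is isomorphic to some $E_f$ with
$\dim_KR_K/(f)\leq c$.
\end{theorem}

\begin{proof}
We first claim that there is an integer $l$, depending only on $R$ and
$r$, such that every reflexive $R_K$-module $M$ of rank $r$ contains
elements $m_0,\ldots,m_r$ with
\begin{equation}\label{two}
\fq^lM\subseteq\sum_iR_Km_i\qquad\text{and}\qquad
\fq^lR_K\subseteq\Fitt_r(M).
\end{equation}

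For a single $M$ such an $l$ exists. Indeed, $M$ is locally free of
rank $r$ on $U_K$, so $\Fitt_r(M)$ has finite colength. Since $\dim
U_K=1$, Forster's argument gives $r+1$ elements which generate $M$ on
$U_K$. (Choose each element to be nonzero in the fibers of the current
quotient at the finitely many points where that quotient is not
locally free, and at one further point while its rank is positive.)

Suppose that no uniform $l$ exists. For each $j$ choose a field $K_j$
and a module $M_j$ for which \eqref{two} fails with $l=j$, and hence
with every $l\leq j$. Each $M_j$ is free over $K_j[[x,y]]$, of rank
$n:=r\cdot\operatorname{rank}_PR$. After choosing bases, the module
structure is given by the $n\times n$ matrices through which a fixed
$P$-basis of $R$ acts.

Let $K$ be an ultraproduct of the $K_j$ along a nonprincipal
ultrafilter. Taking ultraproducts of the coefficients of these
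matrices, we obtain an $R_K$-module $M$ which is free of rank $n$ over
$K[[x,y]]$. Thus $M$ is reflexive of rank $r$, and it satisfies
\eqref{two} for some $l$. Modulo $\fq^{l+1}$, the conditions
\eqref{two} are first-order statements about finitely many of the
coefficients. Here we use that $M$ has a presentation of fixed size
built from the matrices. By \L o\'s's theorem these conditions hold
modulo $\fq^{l+1}$ for infinitely many $M_j$. By Nakayama's lemma,
\eqref{two} holds for those $M_j$. This contradiction proves the
claim.

Now let $E$ be a bundle as in the statement, and set
$M:=\Gamma(U_K,E)$. The module $\Hom(\bigwedge^rM,R_K)$ is free of
rank one; let $\delta$ generate it. We show that
$\Fitt_r(M)\subseteq\im\delta$. Take a surjection $R_K^s\to M$ and
elements $n_1,\ldots,n_{s-r}$ of its kernel, which has rank $s-r$. The
alternating form
$$(v_1,\ldots,v_r)\longmapsto\det(n_1,\ldots,n_{s-r},v_1,\ldots,v_r)$$
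descends to $M$, so it is a multiple of $\delta$. Its values on basis
vectors are, up to sign, the maximal minors of $(n_1,\ldots,n_{s-r})$.
Such minors generate $\Fitt_r(M)$.

Choose $m_0,\ldots,m_r$ as in \eqref{two}, and put
$$f_i:=(-1)^i\delta(m_0\wedge\cdots\wedge\widehat{m_i}\wedge\cdots\wedge m_r).$$
Then $(f)\supseteq\fq^{lr}\im\delta\supseteq\fq^{l(r+1)}R_K$, and
$\sum f_im_i=0$ by Cramer's rule. The $m_i$ generate $E$ and $f$
vanishes nowhere on $U_K$. Hence $E\cong E_f$, and we may take
$c:=\dim_kR/\fq^{l(r+1)}R$.
\end{proof}

The theorem lets us view Frobenius pullback as a piecewise regular
self-map of a variety.

\begin{lemma}\label{family}
Fix $r\geq1$. There are an open subset $V$ of an affine space over
$k$, bundles $E_a$ on $U$ for $a\in V(k)$, and a map $\Psi:V(k)\to
V(k)$ with the following properties.
\begin{enumerate}
\item[i)] Every bundle of rank $r$ with trivial determinant on $U$ is
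isomorphic to some $E_a$.
\item[ii)] The set of $a$ for which $E_a$ is trivial is constructible.
\item[iii)] $F^*E_a\cong E_{\Psi(a)}$ for all $a$.
\item[iv)] $V$ is a finite disjoint union of locally closed
subvarieties, on each of which the coordinates of $\Psi$ are $p$-th
powers of regular functions.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $c$ from Theorem \ref{bounded}, and a $k$-subspace $L\subseteq R$
which maps isomorphically onto $R/\fm^{c+1}$. In the affine space
$L^{r+1}$, let $V$ be the open set of those $a$ for which
$(a)+\fm^{c+1}$ has colength at most $c$. For $a\in V(K)$ we have
$\fm^c\subseteq(a)$ in $R_K$, by Nakayama's lemma. So $E_a$ is
defined.

If $\fm^c\subseteq(f)$ and $f'\equiv f$ modulo $\fm^{c+1}$, then
$f'=(1+\alpha)f$ for a matrix $\alpha$ with entries in $\fm R_K$, and
so $E_{f'}\cong E_f$. Therefore every bundle of rank $r$ with trivial
determinant on $U_K$ is isomorphic to $E_a$ for some $a\in V(K)$. The
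case $K=k$ is i).

The module $\Gamma(U,E_a^\vee)$ is a second syzygy of $R/(a)$. Hence
$E_a$ is trivial if and only if $\Tor_3^R(R/(a),k)=0$. Compute this
Tor with a fixed free resolution of $k$. Since $R/(a)$ is a quotient
of $R/\fm^{c+1}$, its dimension is determined by the ranks of finitely
many matrices with entries polynomial in $a$. This proves ii).

For iii) and iv), by Noetherian induction it is enough to define
$\Psi$ on a dense open subset of each irreducible closed subvariety
$W\subseteq V$. Let $K$ be the function field of $W$, and let $f\in
V(K)$ be the generic point. The entries of $f^p$ lie in
$R\otimes_kK^p$. Applying the above over the field $K^p\supseteq k$,
we find $g\in V(K^p)$ such that $E_{f^p}\cong E_g$ on $U_{K^p}$, and
hence on $U_K$.

Let $R'$ be the localization of $R\otimes_kK$ at $\fm\otimes K$. It is
Noetherian, with completion $R_K$. The kernels of the two maps
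$f^p,g:(R')^{r+1}\to R'$ become isomorphic over $R_K$. Hence they are
isomorphic over $R'$, by \cite[2.5.8]{EGA}. So the two bundles are
already isomorphic on the punctured spectrum of $R'$.

Now $R'$ is the directed union of the rings
$(R\otimes_k\cO(W'))[1/s]$, where $W'\subseteq W$ is a dense affine
open set and $s$ is a unit modulo $\fm$. For one such pair $(W',s)$,
both bundles and the isomorphism are defined over this ring away from
$V(\fm)$. We may also assume that $g$ is a morphism $W'\to V$ whose
coordinates are $p$-th powers in $\cO(W')$. Each $a\in W'(k)$ gives an
$R$-algebra map $(R\otimes_k\cO(W'))[1/s]\to R$. Pulling back along it
gives $E_{a^p}\cong E_{g(a)}$. Set $\Psi(a):=g(a)$.
\end{proof}

\section{Coherence of $R_\infty$ in dimension two}

Over a field which is not algebraic over $\FF_p$, a dominant self-map
of a variety need not have periodic points. It does have them when its
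differential vanishes. The first half of the next proof is the usual
application of Lemma \ref{quote} ii), as in \cite{Fa} and \cite{EM}.

\begin{lemma}\label{periodic}
Let $Y$ be a smooth irreducible variety over $k$, let $Y'\subseteq Y$
be a dense open subset, and let $\psi:Y'\to Y$ be a dominant morphism
with $d\psi=0$. Then there are $a\in Y'(k)$ and $l\geq1$ such that
$\psi^l(a)$ is defined and equals $a$.
\end{lemma}

\begin{proof}
Spread the data out to $\psi:\mathcal{Y}'\to\mathcal{Y}$ over
$S=\Spec C$, where $C\subseteq k$ is a finitely generated
$\FF_p$-algebra. We may assume that $\mathcal{Y}'\subseteq\mathcal{Y}$
are smooth over $S$ with geometrically irreducible fibers, that $\psi$
is dominant on each fiber, and that its relative differential is zero.

Let $s\in S$ be a closed point, with residue field $\FF_Q$. Apply
Lemma \ref{quote} ii) to the graph of $\psi_s$. We get
$b\in\mathcal{Y}'_s(\overline{\FF}_Q)$ with $\psi(b)=\Fr^n(b)$. Both
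$\psi_s$ and $\mathcal{Y}'_s$ are defined over $\FF_Q$. Hence
$\psi^j(b)=\Fr^{nj}(b)$ lies in $\mathcal{Y}'_s$ for all $j$, and so
$\psi^l(b)=b$ for some $l\geq1$.

Consider the fixed scheme of $\psi^l$, inside the open set on which
$\psi^l$ is defined. It is \'etale over $S$, because $1-d(\psi^l)=1$
is invertible. It is not empty, so its image contains the generic
point of $S$. As $k$ is algebraically closed, it has a point over
$\Spec k\to S$.
\end{proof}

\begin{proposition}\label{orbit}
Let $R$ be a surface singularity. If some bundle on $U$ is not
Frobenius-trivial, then there is a nontrivial bundle $E$ on $U$ with
$F^{l*}E\cong E$ for some $l\geq1$.
\end{proposition}

\begin{proof}
Suppose that $E'$ is not Frobenius-trivial. By Lemma \ref{bundle} ii),
neither is $E'\oplus E'^\vee$, which has trivial determinant. In the
notation of Lemma \ref{family}, write this bundle as $E_{a_0}$, and
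set $a_j:=\Psi^j(a_0)$. None of the bundles $E_{a_j}$ is trivial.

The Zariski closures of the sets $\{a_j:j\geq n\}$ decrease with $n$,
so they stabilize at a closed set $Z$. After discarding finitely many
terms, both $O:=\{a_j:j\geq0\}$ and $\Psi(O)$ are dense subsets of
$Z$. Let $Z_1,\ldots,Z_s$ be the irreducible components of $Z$ of
maximal dimension $d$. On a dense open subset $Z_i'\subseteq Z_i$ the
map $\Psi$ is a morphism. It takes values in $Z$, since $O\cap Z_i'$
is dense in $Z_i'$.

By Lemma \ref{family} iv), the set $\Psi(Z\setminus\bigcup Z_i')$ has
closure of dimension less than $d$. As $\Psi(O)$ is dense in $Z$, each
$Z_j$ is dominated by some $Z_i'$. Thus $\Psi$ permutes the $Z_i$
through dominant rational maps. Some power $\Psi^m$, with $m\geq1$,
therefore agrees on a dense open subset of $Z_1$ with a dominant
morphism to $Z_1$ whose differential is zero.

The set of $a\in Z_1$ with $E_a$ trivial is constructible and misses
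the dense set $O\cap Z_1$. So it is nowhere dense. Apply Lemma
\ref{periodic} to a smooth dense open subset of $Z_1$ which avoids it.
We obtain a periodic point $a$ of $\Psi$ with $E_a$ nontrivial. Lemma
\ref{family} iii) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mumford}] Write $A:=R_\infty$.

$iv)\Rightarrow i),\,iii)$ Let $f_1,\ldots,f_n\in A$. Frobenius is an
automorphism of $A$ and of $R^+$, so in studying the relations among
the $f_i$ we may assume that they lie in $R$. Let $E$ be the kernel of
$(f_1,\ldots,f_n):\cO_U^n\to\cO_U$. By Lemma \ref{bundle}, the modules
of relations over $A$ and over $R^+$ are $M_A(E)$ and $M_{R^+}(E)$,
and $E_A$ is trivial. Hence $M_A(E)$ is finitely generated, which
gives i). Also $M_{R^+}(E)=M_A(E)\otimes_AR^+$, which gives iii) by
the equational criterion for flatness.

$i)\Rightarrow ii)$ This is Lemma \ref{quote} v).

$ii)\Rightarrow iv)$ By Lemma \ref{bundle} i), $M:=M_A(E)$ is a second
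syzygy, so it is flat. Tensoring with a flat module commutes with
taking sections over $U_A$. Hence
$$M\otimes_AM_A(E^\vee)=\Gamma(U_A,E_A\otimes E_A^\vee).$$
Write the identity of $E_A$ as a finite sum $\sum m_i\otimes\lambda_i$.
Then $m=\sum\lambda_i(m)m_i$ for all $m\in M$, so $M$ is finitely
generated and projective. Now use Lemma \ref{bundle} ii).

$iii)\Rightarrow v)$ Let $\pi:U'\to U$ be a connected finite \'etale
cover, and set $E:=\pi_*\cO_{U'}$. The cover splits over $U_{R^+}$, so
$M_{R^+}(E)$ is finite free. By flatness this module equals
$M_A(E)\otimes_AR^+$. By faithfully flat descent $M_A(E)$ is finitely
generated and projective, so $E$ is Frobenius-trivial. But
$F^*E\cong E$ because $\pi$ is \'etale. Thus $E$ is trivial, and
$\Gamma(U',\cO)$ is a finite free $R$-algebra. Its discriminant is a
unit on $U$, hence a unit in $R$. So this algebra is \'etale over $R$,
and $U'=U$.

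$v)\Rightarrow iv)$ Combine Proposition \ref{orbit} with Lemma
\ref{quote} i).
\end{proof}

\section{An obstruction to regular covers}

For a surface singularity $R$, set $B:=R\widehat{\otimes}_kR$, and let
$I$ be the kernel of the multiplication map $B\to R$.

\begin{lemma}\label{connected}
Suppose that $\pi_1(U)$ is trivial, and let $T\supseteq R$ be a
module-finite extension domain. Then the punctured spectrum of
$T\otimes_RT$ is connected.
\end{lemma}

\begin{proof}
Enlarging $T$ replaces this space by one which surjects onto it. So we
may assume that $T$ is the integral closure of $R$ in a finite normal
extension $L$ of $\Frac R$. Let $G:=\Aut(L/\Frac R)$. This group acts
transitively on the geometric fibers of $U_T\to U$. Hence the space in
question, $U_T\times_UU_T$, is the union of the graphs $\Gamma_g$ for
$g\in G$. Each graph is irreducible. If $h$ lies in the inertia group
of a height one prime of $T$, then $\Gamma_g$ meets $\Gamma_{gh}$.

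Let $H$ be the normal subgroup generated by these inertia groups. Then
$U_T/H\to U_T/G$ is a connected finite \'etale cover with group $G/H$.
The map $U_T/G\to U$ is a universal homeomorphism, so $U_T/G$ is
simply connected. Hence $H=G$, and the union of the graphs is
connected.
\end{proof}

\begin{proposition}\label{obstruction}
Suppose that $\pi_1(U)$ is trivial and that $R$ has a module-finite
extension $T$ which is a regular local ring. Then $H^3_I(B)=0$.
\end{proposition}

\begin{proof}
We have $T\cong k[[u,v]]$. So $B':=T\widehat{\otimes}_kT$ is a power
series ring in four variables over $k$. It is a module-finite
extension of $B$, and $B'/IB'=T\otimes_RT$. By Lemma \ref{connected}
and Lemma \ref{quote} iii), we have $H^i_I(B')=0$ for $i\geq3$.

Let $n$ be the largest integer with $N:=H^n_I(B)\neq0$. Then $H^n_I$
is right exact, and $H^n_I(B')=N\otimes_BB'$. The Matlis dual of this
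module is $\Hom_B(B',N^\vee)$. Take an associated prime $\fp$ of
$N^\vee$. Since $B'$ is a faithful finite $B$-module, there is a
nonzero map $B'\to B/\fp\subseteq N^\vee$. Therefore
$H^n_I(B')\neq0$, and so $n\leq2$.
\end{proof}

A regular model need not be complete or have perfect residue field,
and it need not be comparable with $R$ by a finite map. The following
category argument removes these difficulties.

\begin{lemma}\label{baire}
Let $R$ be a surface singularity. Suppose that $R\subseteq S_\infty$
is an integral extension, where $S$ is a regular Noetherian domain.
Then $R$ has a module-finite extension which is a regular local ring.
\end{lemma}

\begin{proof}
Since $R$ is Henselian, $S_\infty$ is local of dimension two, with
residue field $k$. So $S$ is local of dimension two; let $\fn$ be its
maximal ideal. Put $T_e:=(\widehat{S})^{1/p^e}$ and
$T_\infty:=\bigcup_eT_e\supseteq S_\infty$. The ideals $\fm T_\infty$
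and $\fn T_\infty$ are finitely generated and have the same radical,
so they define the same topology.

By Kunz's theorem $T_\infty$ is faithfully flat over each $T_e$. Hence
$\fn^jT_\infty\cap T_e=\fn^jT_e$ for all $j$. It follows that
$T_\infty$ is Hausdorff, and that each $T_e$ is a complete, hence
closed, subspace. Thus the sets $R\cap T_e$ are closed subgroups of
$R$, and they cover $R$. By Baire's theorem one of them is open, say
$\fm^j\subseteq T_e$. Then
$$R\subseteq\Frac(T_e)\cap T_\infty=T_e,$$ because $T_e$ is normal.

The residue field of $T_e$ lies between those of $R$ and $T_\infty$,
so it is $k$. The ideal $\fm T_e=\fm T_\infty\cap T_e$ contains a
power of $\fn$. So $T_e/\fm T_e$ is finite-dimensional over $k$. As
$R$ is complete, the regular local ring $T_e$ is finite over $R$, by
\cite[Theorem 8.4]{M}.
\end{proof}

\section{A simply connected singularity with no regular cover}

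In this section $R$ is the ring of Theorem \ref{main}. The partial
derivatives of its equation with respect to $x,y,w$ are $x^{2q}$,
$y^{2q}$ and $x^qy^q$. Also $R/(x,y)=k[w]/(w^q)$. So $R$ is a
two-dimensional hypersurface with an isolated singularity, and hence a
surface singularity in our sense.

The next lemma is a case of Schr\"oer's observation \cite{Sc}. We
include the proof.

\begin{lemma}\label{simply}
The group $\pi_1(U)$ is trivial.
\end{lemma}

\begin{proof}
Put $t:=\tau^q$, $z:=w+\tau$ and
$$G:=z^q+x^qy^qz+x^{2q+1}+y^{2q+1}.$$
Then $R$ is the complete local ring of the surface $G=t$ at the point
$(0,0,\tau)$. Since $t$ is transcendental over $\FF_p$, there is a
subfield $k_1\subseteq k$ such that $t$ is transcendental over $k_1$
and $k$ is algebraic over $k_0:=k_1(t)$.

Consider the two-dimensional regular local ring
$S:=k_1[x,y,z]_{(x,y)}$. It is a $k_0$-algebra through $t\mapsto G$,
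and it is a localization of $k_0[x,y,z]/(G-t)$. Its residue field
$k_1(z)$ is purely inseparable over $k_0$, since $z^q=t$ there.

Let $k_0'$ be the separable closure of $k_0$ in $k$, and set
$$S':=S\otimes_{k_0}k_0',\qquad S'':=S'\otimes_{k_0'}k.$$
The ring $S'$ is integral and ind-\'etale over $S$. Its closed fiber
$k_1(z)\otimes_{k_0}k_0'$ is a separably closed field. So $S'$ is
local, and its Henselization is the strict Henselization of $S$. By
Zariski--Nagata purity, the punctured spectrum of that ring is simply
connected.

The map $\Spec S''\to\Spec S'$ is a universal homeomorphism, and
Henselization commutes with integral extensions. So the Henselization
of $S''$ also has simply connected punctured spectrum. Finally, $S''$
is the local ring of the surface $G=t$ over $k$ at $(0,0,\tau)$, so
its completion is $R$. Apply Lemma \ref{quote} iv).
\end{proof}

We turn to $H^3_I(B)$. Write the coordinates of the second factor of
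$B$ as $x+\xi$, $y+\eta$ and $w+\zeta$. Then
$$B=R[[\xi,\eta,\zeta]]/(\Phi),\qquad I=(\xi,\eta,\zeta)B,$$
where $\Phi$ is the equation of $R$ evaluated at
$(x+\xi,y+\eta,w+\zeta)$. As $q$ is a power of $p$, we have
\begin{equation}\label{phi}
\Phi\equiv\Phi_1:=x^{2q}\xi+y^{2q}\eta+x^qy^q\zeta
\pmod{(\xi^q,\eta^q,\zeta^q)}.
\end{equation}

For a ring $\Lambda$, let $D(\Lambda)$ be the free $\Lambda$-module on
the monomials $\xi^{-i}\eta^{-j}\zeta^{-l}$ with $i,j,l\geq0$. It is a
$\Lambda[[\xi,\eta,\zeta]]$-module, in which a monomial with a
positive exponent is read as zero. Let $D_n(\Lambda)$ be the part with
$i+j+l=n$. The module $D(R)$ is isomorphic to
$H^3_{(\xi,\eta,\zeta)}(R[[\xi,\eta,\zeta]])$. By right exactness,
\begin{equation}\label{coker}
H^3_I(B)\cong D(R)/\Phi D(R).
\end{equation}

From now on let $\Lambda$ be the associated graded ring of $R$ with
respect to $(x,y)$. As $x,y$ is a regular sequence, $\Lambda=C[x,y]$
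with $C:=k[w]/(w^q)$.

\begin{lemma}\label{kernel}
If $\lambda\in D_n(\Lambda)$ and $\Phi_1\lambda=0$, then all
coefficients of $\lambda$ lie in $(x,y)^{nq}$.
\end{lemma}

\begin{proof}
View $\lambda$ as a $\Lambda$-linear functional on the forms of degree
$n$ in $\Lambda[\xi,\eta,\zeta]$. Its values on monomials are its
coefficients. The condition $\Phi_1\lambda=0$ says that $\lambda$
vanishes on the multiples of $\Phi_1$. Define a map of graded
$\Lambda$-algebras
$$\theta:\Lambda[\xi,\eta,\zeta]/(\Phi_1)\longrightarrow\Lambda[u,v],$$
$$\xi\mapsto y^qu,\qquad\eta\mapsto x^qv,\qquad\zeta\mapsto-x^qu-y^qv.$$
It is well defined, since these substitutions send $\Phi_1$ to zero.

After inverting $x$, the relation $\Phi_1$ eliminates $\xi$, and the
images of $\eta,\zeta$ form a basis of the linear forms in $u,v$. So
$\theta$ becomes an isomorphism. By symmetry the same holds after
inverting $y$. Hence $\lambda=\lambda'\circ\theta$ for a functional
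$\lambda'$ whose values on the monomials in $u,v$ lie in
$\Lambda_x\cap\Lambda_y=\Lambda$. The image under $\theta$ of a
monomial of degree $n$ has coefficients in $(x^q,y^q)^n$. The lemma
follows.
\end{proof}

\begin{proposition}\label{nonzero}
We have $H^3_I(B)\neq0$.
\end{proposition}

\begin{proof}
For $a\in R$, let $\operatorname{ord}(a)$ be its $(x,y)$-adic order.
Give the term $a\,\xi^{-i}\eta^{-j}\zeta^{-l}$ the weight
$$\operatorname{ord}(a)-q(i+j+l).$$
The weight of a nonzero element of $D(R)$ is the least weight of its
terms. This filters $D(R)$, with associated graded module
$D(\Lambda)$.

Multiplication by $\xi$, $\eta$ or $\zeta$ raises weights by at least
$q$. So $\Phi_1$ raises weights by at least $3q$. By \eqref{phi},
$\Phi-\Phi_1$ raises them by at least $q^2$, and $q^2>3q$. Therefore
$\Phi$ raises weights by at least $3q$, and the induced map of degree
$3q$ on $D(\Lambda)$ is $\Phi_1$. By Lemma \ref{kernel}, this map is
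injective in every negative weight.

By \eqref{coker}, it suffices to show that $1\notin\Phi D(R)$. Suppose
that $\Phi\delta=1$. The element $1$ has weight zero, so $\delta$ has
weight at most $-3q$. Let $\overline{\delta}\in D(\Lambda)$ be its
initial form. Then $\Phi_1\overline{\delta}\neq0$, so
$\Phi_1\overline{\delta}$ is the initial form of $\Phi\delta=1$. This
is impossible, because all coefficients of $\Phi_1\overline{\delta}$
lie in $(x,y)\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
i) Normality was checked at the start of this section, and the rest is
Lemma \ref{simply}.

ii) This follows from part i) and Propositions \ref{obstruction} and
\ref{nonzero}.

iii) The ring $R_\infty$ is coherent by part i) and Theorem
\ref{mumford}. The second assertion follows from part ii) and Lemma
\ref{baire}.
\end{proof}

\begin{remark}
In the proof of Lemma \ref{simply}, the ring $S'$ is regular and
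Noetherian, because its Henselization is. Also
$S''_\infty=S'_\infty$. Thus the algebraic local ring $S''$ has a
regular model, while its completion $R$ has none.
\end{remark}

\section{Some questions}

The transcendence of $\tau$ is used only in Lemma \ref{simply}. We
have no example over the algebraic closure of a finite field.

\begin{question}
Does every simply connected surface singularity with residue field
$\overline{\FF}_p$ have a regular module-finite extension?
\end{question}

Proposition \ref{obstruction} gives a necessary condition for such an
extension. We do not know whether it is sufficient.

\begin{question}
Let $R$ be a simply connected surface singularity with $H^3_I(B)=0$.
Does $R$ have a regular model?
\end{question}

\end{document}
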